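\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{addendum}[theorem]{Addendum}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
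\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}

\title{Moment map flows and regular variation of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a reductive group $G$ with maximal compact subgroup $K$ act on a compact K\"ahler manifold with moment map $\mu$, and let $g$ solve $\dot g g^{-1}=-\mu(gx)$. As a function of $e^t$, the curve $g$ is regularly varying, its index being a matrix. When this leading term is divided out, the remainder is asymptotic to a curve of the same kind, run in logarithmic time. Iterating, we find commuting matrices $\beta_0,\ldots,\beta_r$ and $g_0\in G$ such that the distance from $Kg(t)$ to $K\exp(-\beta_0t-\beta_1\log t-\beta_2\log\log t-\cdots)g_0$ tends to zero. For a semistable point of a projective variety, $\beta_0=0$ and the matrices $2\beta_j$, $j\geq1$, form the iterated balanced filtration. This proves a conjecture of Ib\'a\~nez N\'u\~nez, which predicts a bounded remainder and is modelled on a theorem of Haiden, Katzarkov, Kontsevich and Pandit for quivers. The expansion also holds for real reductive groups acting linearly, and for Donaldson's heat flow, in any dimension, on a semistable bundle with locally free graded object.
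\end{abstract}

\tableofcontents

\section{Introduction}

This paper is concerned with the differential equation
\begin{equation}\label{E:flow}
\dot g(t)\,g(t)^{-1}=-\mu(g(t)x),\qquad t\geq0,
\end{equation}
and with the question whether its solutions satisfy
\begin{equation}\label{E:aim}
d\Bigl(Kg(t),\;K\exp\Bigl\{-\sum_{j=0}^r\ell_j(t)\beta_j\Bigr\}g_0\Bigr)\to0,\qquad t\to\infty .
\end{equation}
Here $G=K\exp\fp$ is a reductive group of matrices acting on a manifold $M$ with moment map $\mu:M\to\fp$, the point $x\in M$ is fixed, and $d$ is the distance on the symmetric space $K\backslash G$. The \emph{rate functions} are $\ell_0(t)=t$ and $\ell_j=\log\ell_{j-1}$. We call the commuting elements $\beta_j\in\fp$ the \emph{index matrices} and $g_0\in G$ the \emph{frame}.

Two comments help to read these formulas. First, \eqref{E:flow} is the negative gradient flow of the Kempf--Ness function of $x$, and $g(t)x$ follows the negative gradient of $|\mu|^2/2$. Second, if $a(t)$ denotes the exponential in \eqref{E:aim}, then \eqref{E:aim} says that $g^*g=(ag_0)^*(1+o(1))(ag_0)$. It therefore gives the evolving metric $g^*g$ up to asymptotic equivalence in every direction.

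Equation \eqref{E:flow} links invariant theory to symplectic geometry. It goes back to Kempf and Ness \cite{KN}, Kirwan \cite{Kirwan} and Ness \cite{Ness}; for real groups see \cite{HSS}, and for a full account see \cite{GRS}. For an unstable point, the leading term $\beta_0$ is the optimal destabilising direction of Kempf \cite{Kempf}; see also \cite{HS}. Chen and Sun \cite{CS} showed that the flow has a limiting direction for strictly semistable points as well. Iterated logarithms were discovered by Haiden, Katzarkov, Kontsevich and Pandit. They obtained \eqref{E:aim}, with a bounded left-hand side, for semistable representations of quivers \cite{HKKP1} and for the Yang--Mills flow on Riemann surfaces \cite{HKKP2}. A commutative counterpart occurs in the study of gradient descent \cite{Soudry}. Ib\'a\~nez N\'u\~nez \cite{IN} then attached a sequence of cocharacters, the \emph{iterated balanced filtration}, to a semistable point for an arbitrary reductive group, and showed that it generalises the filtration of \cite{HKKP1}. He conjectured that it supplies the coefficients of $\log t,\log\log t,\ldots$ in the flow, up to a bounded term. To our knowledge the conjecture has remained open.

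We address four questions.
\begin{itemize}
\item Is there an expansion in iterated logarithms for every reductive group, every compact K\"ahler manifold and every point, semistable or not?
\item In the algebraic case, are its coefficients the conjectured ones?
\item Can the bounded remainder be improved to one that tends to zero?
\item Does the result on Riemann surfaces extend to higher dimensions?
\end{itemize}
The first three have a positive answer (Theorems~\ref{T:repr} and~\ref{T:alg}). So has the fourth, for semistable bundles whose graded object is locally free (Theorem~\ref{T:bundle}). We do not treat bundles with a singular graded sheaf.

The proof has a parallel in the theory of generalised regular variation of Omey and Segers \cite{OS}. They build an expansion by zooming in repeatedly on the remainder term. They handle several rates at once by letting the index of regular variation be a matrix $B$, with limits of the form $c^B$, and they control remainders by Potter bounds in which the eigenvalues of $B$ appear. We use their language rather than their theorems. The function $\Phi(t)=g(\log t)$ satisfies
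\[
\Phi(ct)\Phi(t)^{-1}\to c^{-\beta},\qquad c>0,
\]
for an index matrix $\beta$. The eigenvalues of $\beta$ split the directions transverse to the limiting orbit into three groups. Those with negative eigenvalue are absent, and those with positive eigenvalue are removed by a Potter bound. Those with eigenvalue zero carry the remainder, which in time $\log t$ solves \eqref{E:flow} again, on a space of smaller dimension.

Two ingredients are borrowed. Comparing the flow with approximate solutions whose error is integrable is the method of \cite{HKKP1,HKKP2}. Passing to the linear action of the stabiliser of the limit is done in \cite{CS}. The remainder $o(1)$ comes from restarting the comparison at later and later times and showing that the resulting expansions form a Cauchy sequence.

\subsection{Outline}

Sections~\ref{S:rays}--\ref{S:repr} contain the general theory. Section~\ref{S:rays} compares expansions of the type \eqref{E:aim}. Section~\ref{S:index} deals with the first index matrix. The remainder is analysed in Section~\ref{S:repr}, which ends with the representation theorem. Projective varieties and vector bundles are the subject of Sections~\ref{S:alg} and~\ref{S:bundles}, and Section~\ref{S:examples} gives examples.

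\subsection{Conventions}

The group $G$ is a closed connected subgroup of $GL_n(\RR)$ whose Lie algebra $\fg$ is stable under transposition, written $*$. Connected complex reductive groups are included. We write $\fg=\fk\oplus\fp$ for the decomposition into skew and symmetric matrices and $K=G\cap O(n)$, so that $G=K\exp\fp$. We fix an inner product on $\fg$ for which $\fk\perp\fp$ and the adjoint of $\ad\xi$ is $\ad\xi^*$. Subgroups inherit this inner product.

On $K\backslash G$, the speed of a curve $Kg(t)$ is the norm of the $\fp$-component $(\dot gg^{-1})_\fp$. This space is complete, simply connected and non-positively curved, and right translations are isometries. Its geodesics are $s\mapsto Ke^{s\xi}g$ with $\xi\in\fp$, and $d(Kg,Ke^\xi g)=|\xi|$. For two curves in $K\backslash G$ put
\[
d_\infty(R,R')=\limsup_{t\to\infty}d(R(t),R'(t)).
\]
For an action on a manifold, $\xi\cdot z$ is the derivative of $e^{s\xi}z$ at $s=0$.

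\section{Logarithmic rays}\label{S:rays}

Each $\ell_j$ tends to infinity and is of smaller order than its predecessor, so $(\ell_0,\ldots,\ell_r)$ is a rate vector in the sense of \cite{OS}. This makes the expansions in \eqref{E:aim} rigid.

\begin{definition}
A \emph{logarithmic ray} is a curve $R(t)=Ka(t)g_0$, defined for large $t$, where $g_0\in G$ and $a(t)=\exp\{-\sum_{j=0}^r\ell_j(t)\beta_j\}$ with commuting $\beta_j\in\fp$. When rays are compared, the shorter list of index matrices is padded with zeroes.
\end{definition}

Replacing each $\ell_j(t)$ by $\ell_j(t)+c_j+o(1)$ produces a curve at $d_\infty$-distance zero from a ray with the same index matrices. In particular, shifts of time are harmless.

\begin{proposition}\label{P:rays}
\begin{enumerate}
\item[(a)] Let $R=Kag_0$ and $R'=Ka'g_0'$ be logarithmic rays with $d_\infty(R,R')<\infty$. Then there are $k\in K$ and $p\in\fp$ such that $\beta_j'=k\beta_jk^{-1}$ and $[p,\beta_j]=0$ for all $j$, and $d_\infty(R',Kae^pg_0)=0$.
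\item[(b)] If logarithmic rays $R_n$ satisfy $d_\infty(R_n,R_m)\to0$ as $n,m\to\infty$, then $d_\infty(R_n,R)\to0$ for some logarithmic ray $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The matrix $m(t)=a'(t)g_0'g_0^{-1}a(t)^{-1}$ stays in a compact subset of $G$. Let $\Pi_\omega$ and $\Pi'_\alpha$ be the projections onto the joint eigenspaces of $(\beta_j)$ and $(\beta_j')$. Then
\[
\Pi'_\alpha m(t)\Pi_\omega=\exp\Bigl\{\sum_j(\omega_j-\alpha_j)\ell_j(t)\Bigr\}\,\Pi'_\alpha g_0'g_0^{-1}\Pi_\omega .
\]
If $\alpha\neq\omega$, the scalar factor tends to $0$ or to $\infty$, so the block, being bounded, tends to zero. Hence $m(t)$ converges to some $m\in G$ with $m\beta_j=\beta_j'm$. As $\beta_j$ and $\beta_j'$ are symmetric, $m^*m$ commutes with $\beta_j$. Write $m=ke^p$. Then $[p,\beta_j]=0$ and $\beta'_j=k\beta_jk^{-1}$, and
$d(R'(t),Ka(t)e^pg_0)=d(Km(t),Ke^p)\to0$.

(b) We may assume that all $R_n$ are at finite distance from $R_1=Kag_0$. By (a) we may replace $R_n$ by $Ke^{p_n}ag_0$, where $p_n$ commutes with every $\beta_j$. Then $d_\infty(R_n,R_m)=d(Ke^{p_n},Ke^{p_m})$, so $p_n$ converges to some $p$. Take $R=Kae^pg_0$.
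\end{proof}

\section{Flow lines and their index matrices}\label{S:index}

We describe the spaces to which the theory applies, show that the flow is a contraction, and find the first index matrix. The last subsection explains where the logarithms come from.

\subsection{Gradient spaces}

Let $G$ act smoothly on a Riemannian manifold $M$, with $K$ acting by isometries. Let $\mu:M\to\fp$ be smooth and $K$-equivariant, and suppose that
\begin{equation}\label{E:grad}
\grad\ip{\mu}{\xi}(z)=\xi\cdot z,\qquad \xi\in\fp,\ z\in M.
\end{equation}
Equivariance and \eqref{E:grad} give
\begin{equation}\label{E:cross}
\ip{\kappa\cdot z}{\xi\cdot z}=\ip{[\kappa,\mu(z)]}{\xi},\qquad\kappa\in\fk,\ \xi\in\fp.
\end{equation}
By a \emph{gradient space} we mean a space of one of the following three classes.
\begin{enumerate}
\item[(V)] A Euclidean space $V$ on which $G$ acts linearly, $K$ by isometries and $\fp$ by symmetric operators. Here $\mu=\nu$, where $\ip{\nu(v)}{\xi}=\frac12\ip{\xi v}{v}$.
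\item[(P)] The real projective space $\PP(V)$ of such a $V$, or the complex one if $V$ is Hermitian and the action is complex linear. The metric is induced by the unit sphere, and $\mu([v])=\nu(v)/|v|^2$.
\item[(K)] A K\"ahler manifold with a holomorphic action of $G=K^\CC$ such that $K$ acts isometrically with an equivariant moment map, regarded as a map into $\fp=i\fk$.
\end{enumerate}

A solution $g$ of \eqref{E:flow} is a \emph{flow line} for $x$, and $z(t)=g(t)x$ is its \emph{trajectory}. We have $\dot z=-\mu(z)\cdot z=-\frac12\grad|\mu|^2$. Thus $|\mu(z(t))|$ is non-increasing, and flow lines exist for all $t\geq0$.

In each class, $F=|\mu|^2$ satisfies the {\L}ojasiewicz inequality: near any point $y$, one has $|F-F(y)|^\vartheta\leq C|\grad F|$ for some $\vartheta\in(0,1)$. In (V) and (P), this is because $F$ is real analytic. In (K) it follows from the local normal form of the moment map, an argument due to Duistermaat; see \cite{Lerman}. The standard consequence is that a relatively compact trajectory has finite length and converges to a point $y$. Since $|F-F(y)|\leq C'|\dot z|$ near $y$, we also have
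\begin{equation}\label{E:Loj}
\int_0^\infty\bigl(|\mu(z(t))|^2-|\mu(y)|^2\bigr)\,dt<\infty .
\end{equation}
Trajectories are relatively compact when $M$ is compact. They are so in class (V) too, where $\frac{d}{dt}|z|^2=-4|\nu(z)|^2$.

\subsection{Contraction and regular variation}

The \emph{defect} of a $C^1$ curve $g$ in $G$ is $e(t)=|(\dot gg^{-1})_\fp+\mu(gx)|$. It depends only on the curve $Kg$.

\begin{proposition}\label{P:contr}
If $g_1$ and $g_2$ have defects $e_1$ and $e_2$, then $D(t)=d(Kg_1(t),Kg_2(t))$ satisfies
\[
D(t)\leq D(\tau)+\int_\tau^t(e_1+e_2),\qquad t\geq\tau.
\]
\end{proposition}

\begin{proof}
Where $D>0$, we may multiply $g_2$ on the left by a curve in $K$ so that $g_2=e^{D\xi}g_1$ with $\xi\in\fp$, $|\xi|=1$. The first variation formula and \eqref{E:grad} give
\[
\dot D=\ip{\dot g_2g_2^{-1}-\dot g_1g_1^{-1}}{\xi}
\leq e_1+e_2-\ip{\mu(g_2x)-\mu(g_1x)}{\xi}
=e_1+e_2-\int_0^D|\xi\cdot e^{s\xi}g_1x|^2\,ds .\qedhere
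\]
\end{proof}

\begin{proposition}[The index matrix]\label{P:index}
Let the trajectory of a flow line $g$ converge to $y$, and put $\beta=\mu(y)$.
\begin{enumerate}
\item[(a)] We have $\beta\cdot y=0$, and $g(t+s)g(t)^{-1}\to e^{-s\beta}$ locally uniformly in $s$.
\item[(b)] We have $|\beta|=\inf_{Gx}|\mu|$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The limit of a trajectory is a stationary point. As a function of $s$, the matrix $g(t+s)g(t)^{-1}$ solves a linear differential equation whose coefficient tends to $-\beta$.

(b) Let $g'$ be any flow line for $x$. Its speed is at most $|\mu(g'(0)x)|$. By Proposition~\ref{P:contr},
\[
d(Kg(t),Kg(t+s))\leq2d(Kg(0),Kg'(0))+s|\mu(g'(0)x)| .
\]
By (a), the left-hand side tends to $s|\beta|$ as $t\to\infty$. Divide by $s$ and let $s\to\infty$. This gives $|\beta|\leq\inf_{Gx}|\mu|$, and the reverse inequality is clear.
\end{proof}

Part (a) is the regular variation of $\Phi$ announced in the introduction. Part (b) is known as the moment limit theorem \cite{GRS}.

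\subsection{Null vectors and logarithmic time}

In class (V), a vector $w$ is \emph{null} if $0\in\overline{Gw}$.

\begin{proposition}\label{P:null}
Let $w\neq0$ be null. Let $k$ and $\tilde k$ be flow lines for $w\in V$ and $[w]\in\PP(V)$ with $k(0)=\tilde k(0)$, and put $b=\inf_{G[w]}|\mu|$. Then $b>0$, and:
\begin{enumerate}
\item[(a)] $k(t)=\tilde k(s(t))$, where $s(t)=(4b^2)^{-1}\log t+c+o(1)$ for some constant $c$;
\item[(b)] $|k(t)w|$ decreases to zero, and $\int_0^\infty|k(t)w|^3\,dt\leq|k(0)w|/(2b^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $w(t)=k(t)w$; its norm is non-increasing. Fix $h\in G$ and write $Kh=Ke^\xi k(t)$, so that $|\xi|=D(t):=d(Kk(t),Kh)$. The function $u\mapsto\frac14|e^{u\xi}w(t)|^2$ is convex, with derivative $\ip{\nu(w(t))}{\xi}$ at $0$. Hence
\[
\tfrac12\tfrac{d}{dt}D^2=\ip{\nu(w(t))}{\xi}\leq\tfrac14\bigl(|hw|^2-|w(t)|^2\bigr).
\]
As $D^2\geq0$, we get $\lim|w(t)|\leq|hw|$. Since $h$ is arbitrary, $w(t)\to0$.

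By homogeneity, $k(t)=\tilde k(s(t))$ with $s(t)=\int_0^t|w|^2$, and
\[
\frac{d}{ds}\log|w|^2=-4|\mu([w])|^2 .
\]
The right-hand side is bounded, so $s(t)\to\infty$. By \eqref{E:Loj} and Proposition~\ref{P:index}(b), $|w|^2\sim Ce^{-4b^2s}$ with $C>0$. Hence $b>0$ and $t=\int|w|^{-2}ds\sim C'e^{4b^2s}$, which is (a). Finally, $\frac{d}{dt}|w|^{-2}=4|\mu([w])|^2\geq4b^2$. Thus $|w(t)|^2\leq(|w(0)|^{-2}+4b^2t)^{-1}$, and integration gives (b).
\end{proof}

\section{Slices, Potter bounds, and the representation theorem}\label{S:repr}

Throughout this section, $M$ is a gradient space and $g$ is a flow line for $x$ whose trajectory converges to $y$. We put $\beta=\mu(y)$ and study what is left of $g$ once $e^{-t\beta}$ has been divided out.

\subsection{The stabiliser of the limit}

Let $\fg^c$ be the eigenspace of $\ad\beta$ with eigenvalue $c$. Let $H$ be the identity component of the group of elements that fix $y$ and centralise $\beta$. Its Lie algebra is $\fh=\{\xi\in\fg^0:\xi\cdot y=0\}$, and $\beta$ is a central element of $\fh$.

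\begin{lemma}\label{L:stab}
\begin{enumerate}
\item[(a)] The algebra $\fh$ is stable under transposition and contains every $p\in\fp$ with $p\cdot y=0$.
\item[(b)] For $c<0$, the map $\xi\mapsto\xi\cdot y$ is injective on $\fg^c$.
\item[(c)] The isotropy representation of $H$ on $T=T_yM$ is of class \textup{(V)}. There is a diffeomorphism $\sigma$ from a ball about $0\in T$ onto a neighbourhood of $y$ such that $\sigma(0)=y$, $d\sigma_0$ is the identity, and $d\sigma_v(\xi v)=\xi\cdot\sigma(v)$ for $\xi\in\fh$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi=\kappa+p\in\fg^c$ with $\kappa\in\fk$ and $p\in\fp$. Then $[\beta,\kappa]=cp$ and $[\beta,p]=c\kappa$. By \eqref{E:cross},
\[
|\xi\cdot y|^2=|\kappa\cdot y|^2+|p\cdot y|^2-2c|p|^2 .
\]
This proves (b) and the first half of (a). If $p\in\fp$ and $p\cdot y=0$, then \eqref{E:cross} gives $\ip{\kappa}{[\beta,p]}=0$ for all $\kappa\in\fk$. Hence $[\beta,p]=0$ and $p\in\fh$.

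For (c), note that $\xi\in\fh\cap\fp$ acts on $T$ as the Hessian of $\ip{\mu}{\xi}$, which is symmetric. In class (V), take $\sigma(v)=y+v$. In class (P), represent $y$ by a unit vector and take $\sigma(v)=[y+v]$ for $v\perp y$; by (a), $\fh$ preserves $y^\perp$. In class (K), average a holomorphic chart over the compact group $H\cap K$. The resulting chart linearises $\fh\cap\fk$, and hence its complexification $\fh$.
\end{proof}

Consequently $k\sigma(v)=\sigma(kv)$ whenever $k$ is joined to the identity by a path in $H$ that keeps $v$ inside the ball.

The subspace $N=(\fg\cdot y)^\perp$ of $T$ is $H$-invariant. Let $T^c$ be the eigenspaces of $\beta$ on $T$. Split $N=N^-\oplus N^0\oplus N^+$ according to the sign of the eigenvalue, and write $v=v^-+v^0+v^+$ accordingly. Let $\nu:N\to\fh\cap\fp$ be the map of class (V) for $H$. By \eqref{E:grad}, $d\mu_y$ vanishes on $N$. Therefore
\begin{equation}\label{E:Taylor}
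\mu(\sigma(v))=\beta+\nu(v)+q(v)+O(|v|^3),\qquad v\in N,
\end{equation}
where $q$ is quadratic with values in the orthogonal complement $\mathfrak m$ of $\fh\cap\fp$ in $\fp$. The operator $S\xi=d\mu_y(\xi\cdot y)$ on $\fp$ satisfies $\ip{S\xi}{\eta}=\ip{\xi\cdot y}{\eta\cdot y}$. By Lemma~\ref{L:stab}(a), it restricts to an automorphism of $\mathfrak m$.

Let $\eta$ range over a complement in $\fg$ of the Lie algebra of the stabiliser of $y$, and $v$ over $N$. The map $(\eta,v)\mapsto e^\eta\sigma(v)$ is a local diffeomorphism at the origin. So for large $t$ we can write
\begin{equation}\label{E:gamma}
g(t)=e^{\eta(t)}\gamma(t),\qquad\gamma(t)x=\sigma(v(t)),
\end{equation}
with smooth functions $\eta(t)\to0$ and $v(t)\to0$, where $v(t)\in N$.

\subsection{Eigenvalues of the index matrix}

\begin{proposition}\label{P:eigen}
For all sufficiently large $t$:
\begin{enumerate}
\item[(a)] $v^-(t)=0$;
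\item[(b)] the vectors $v^0(t)$ lie in a single $H$-orbit, and are null for $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By \eqref{E:Taylor}, $|\mu(\sigma(w))|^2=|\beta|^2+\ip{\beta w}{w}+O(|w|^3)$ for $w\in N$. Fix a small $\eps>0$ such that this is less than $|\beta|^2$ for all $w\in N^-$ of norm $\eps$. Suppose that $v^-(t_n)\neq0$ with $t_n\to\infty$. Choose $s_n\geq0$ such that $|e^{-s_n\beta}v^-(t_n)|=\eps$. The path $e^{-s\beta}v(t_n)$, $0\leq s\leq s_n$, stays in the ball, so $\sigma(e^{-s_n\beta}v(t_n))\in Gx$. A subsequence of these points converges to $\sigma(w)$ with $w\in N^-$ and $|w|=\eps$. This contradicts Proposition~\ref{P:index}(b).

(b) Let $X_\xi$ be the vector field of $\xi\in\fg$, pulled back by $\sigma$. For $\xi\in\fg^c$ and small $v\in N^0\oplus N^+$,
\[
X_\xi(e^{-s\beta}v)=e^{s(c-\beta)}X_\xi(v),\qquad s\geq0 .
\]
The left-hand side tends to $X_\xi(v^0)$ as $s\to\infty$. Hence $X_\xi(v)$ has no component in $T^{c'}$ for $c'<c$, and its component in $T^c$ is $X_\xi(v^0)$.

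By \eqref{E:gamma}, $\dot v=X_\xi(v)$ with $\xi=\dot\gamma\gamma^{-1}=\sum_c\xi^c$, $\xi^c\in\fg^c$. Suppose that the least $c$ with $\xi^c\neq0$ is negative. The component of $\dot v$ in $T^c$ is then $X_{\xi^c}(v^0)$. It vanishes by (a), which for small $v^0$ contradicts Lemma~\ref{L:stab}(b). So $\xi^c=0$ for $c<0$, and the component in $T^0$ gives $\dot v^0=X_{\xi^0}(v^0)$.

Write $\xi^0=\xi'+\xi''$ with $\xi'\in\fh$ and $\xi''\in\fg^0$ orthogonal to $\fh$. Then $X_{\xi''}(v^0)=\dot v^0-\xi'v^0$ lies in $N$. On the other hand,
\[
X_{\xi''}(v^0)=\xi''\cdot y+O(|\xi''||v^0|),
\]
where $\xi''\cdot y$ is orthogonal to $N$ and has norm comparable to $|\xi''|$. So $\xi''=0$ for large $t$. Thus $\dot v^0=\xi'(t)v^0$ with $\xi'$ continuous, and $v^0(t)$ stays in one $H$-orbit. It is null because $v^0(t)\to0$.
\end{proof}

\subsection{The remainder}

For large $\tau$, let $k_\tau:[\tau,\infty)\to H$ be the flow line for the vector $v^0(\tau)$ in the space $N^0$ of class (V), with $k_\tau(\tau)=1$. Put
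\[
g_\tau(t)=k_\tau(t)\,e^{-(t-\tau)\beta}\,\gamma(\tau),\qquad t\geq\tau .
\]

\begin{proposition}\label{P:zoom}
We have $\sup_{t\geq\tau}d(Kg(t),Kg_\tau(t))\to0$ as $\tau\to\infty$.
\end{proposition}

\begin{proof}
All constants below are independent of $\tau$. Put $w(t)=k_\tau(t)v^0(\tau)$ and $u(t)=k_\tau(t)e^{-(t-\tau)\beta}v^+(\tau)$. By Propositions~\ref{P:eigen}(b) and~\ref{P:null}(b),
\begin{equation}\label{E:w}
|w(t)|\leq|v(\tau)|,\qquad\int_\tau^\infty|w|^3\,dt\leq C|v(\tau)| .
\end{equation}
In particular $|\dot k_\tau k_\tau^{-1}|\leq C|v(\tau)|^2$. So for each $\eps>0$ and all large $\tau$, the operator norm on $N$ obeys the Potter bound
\[
\|k_\tau(t)\|\leq e^{\eps(t-\tau)},\qquad t\geq\tau .
\]
Take $\eps$ to be half the least eigenvalue of $\beta$ on $N^+$, if $N^+\neq0$. Then
\begin{equation}\label{E:u}
|u(t)|\leq e^{-\eps(t-\tau)}|v(\tau)| .
\end{equation}
Both $w$ and $u$ therefore stay small, and $g_\tau(t)x=\sigma(w(t)+u(t))$.

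The term $q(w)$ in \eqref{E:Taylor} need not be integrable in time, so we remove it. Put $\phi=-S^{-1}q(w)\in\mathfrak m$ and $\tilde g=e^\phi g_\tau$. Then $\phi=O(|w|^2)$ and $\dot\phi=O(|w||\dot w|)=O(|w|^4)$. By \eqref{E:Taylor},
\[
\mu(\tilde gx)=\mu(\sigma(w))+S\phi+O(|u|+|w|^3)=\beta+\nu(w)+O(|u|+|w|^3).
\]
On the other hand, $\dot{\tilde g}\tilde g^{-1}=-\Ad(e^\phi)(\beta+\nu(w))+O(|\dot\phi|)$. Since $[\fp,\fp]\subset\fk$,
\[
(\dot{\tilde g}\tilde g^{-1})_\fp=-\beta-\nu(w)+O(|w|^4).
\]
The defect of $\tilde g$ is thus $O(|u|+|w|^3)$. By \eqref{E:w} and \eqref{E:u}, its integral is $O(|v(\tau)|)$. Moreover $d(K\tilde g,Kg_\tau)=|\phi|=O(|v(\tau)|^2)$, and $d(Kg(\tau),Kg_\tau(\tau))=d(Ke^{\eta(\tau)},K)\to0$. Now apply Proposition~\ref{P:contr} to $g$ and $\tilde g$.
\end{proof}

\subsection{Representation theorem}

\begin{theorem}[Representation theorem for flow lines]\label{T:repr}
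Let $M$ be a gradient space, and let $g$ be a flow line for $x$ with relatively compact trajectory. Then \eqref{E:aim} holds for some $g_0\in G$ and some commuting, pairwise orthogonal $\beta_0,\ldots,\beta_r\in\fp$, of which $\beta_1,\ldots,\beta_r$ are non-zero. The matrix $\beta_0$ is conjugate under $K$ to $\lim\mu(g(t)x)$. Up to simultaneous conjugation by $K$, the index matrices depend only on the orbit $Gx$.
\end{theorem}

Say that $(\beta_0,\ldots,\beta_r;g_0)$ \emph{describes} $x$ if the corresponding ray is at finite $d_\infty$-distance from one, and hence every, flow line for $x$.

\begin{addendum}\label{A:rec}
Let $\tau$ be large. If $v^0(\tau)=0$, then $(\beta;\gamma(\tau))$ describes $x$. Otherwise, if $(\beta_0',\ldots,\beta'_{r-1};h_0)$ describes $[v^0(\tau)]\in\PP(N^0)$ for the group $H$, then $x$ is described by
\begin{equation}\label{E:rec}
\Bigl(\beta,\ \frac{\beta_0'}{4|\beta_0'|^2},\ \beta_1',\ldots,\beta_{r-1}';\ h_0\gamma(\tau)\Bigr).
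\end{equation}
\end{addendum}

\begin{proof}
We use induction on $\dim M$, for all groups at once. Fix a large $\tau$. If $v^0(\tau)=0$, which is certainly the case when $\dim M=0$, then $k_\tau\equiv1$ and $Kg_\tau$ is a logarithmic ray with $r=0$.

Otherwise, $\PP(N^0)$ is a compact gradient space for $H$ of smaller dimension than $M$. By induction, the flow line $\tilde k$ for $[v^0(\tau)]$ with $\tilde k(0)=1$ is at $d_\infty$-distance zero from a ray in $(H\cap K)\backslash H$, with index matrices $\beta_0',\ldots,\beta'_{r-1}$. By Propositions~\ref{P:index}(b) and~\ref{P:null}, we have $\beta'_0\neq0$ and $k_\tau(t)=\tilde k(s)$, where
\[
s=\frac{\ell_1(t)}{4|\beta_0'|^2}+c_0+o(1),\qquad
\ell_j(s)=\ell_{j+1}(t)+c_j+o(1),\quad j\geq1 .
\]
Since $\beta$ is central in $H$, the curve $Kg_\tau$ is at $d_\infty$-distance zero from a logarithmic ray $R_\tau$ with the index matrices in \eqref{E:rec}. With Proposition~\ref{P:zoom}, this gives the addendum.

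To check orthogonality, let $\chi:H\to\RR$ be the homomorphism with differential $\ip{\beta}{\cdot}$. It exists because this linear form vanishes on $[\fh,\fh]$ and on $\fh\cap\fk$, and it is a Lipschitz function on $(H\cap K)\backslash H$. As $\ip{\beta}{\nu(w)}=\frac12\ip{\beta w}{w}=0$ on $N^0$, we have $\chi(\tilde k(s))=0$. So $\sum_j\ell_j(s)\ip{\beta}{\beta'_j}$ is bounded, and every coefficient vanishes.

By Proposition~\ref{P:zoom}, $d_\infty(Kg,R_\tau)\to0$ as $\tau\to\infty$. Proposition~\ref{P:rays}(b) then yields a ray $R$ with $d_\infty(Kg,R)=0$. By Proposition~\ref{P:rays}(a), its index matrices are conjugate under $K$ to those of $R_\tau$.

Finally, any two flow lines for $x$ are at bounded distance, and $g\gamma^{-1}$ is a flow line for $\gamma x$. So the last assertion follows from Proposition~\ref{P:rays}(a).
\end{proof}

\begin{remark}
(a) By orthogonality, $r$ is at most the dimension of a maximal abelian subspace of $\fp$. Example~\ref{Ex:torus} shows that this bound is attained.

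(b) If $M$ is not compact, some hypothesis on the trajectory is needed. Let $\CC^*$ act on itself. Any smooth function of $\log|z|$ with positive derivative is the moment map of a K\"ahler metric. If it equals $-(\log|z|)^{-2}$ for large $|z|$, then $\log|g(t)|$ can grow like $t^{1/3}$.
\end{remark}

\section{Special cases. I. Projective varieties}\label{S:alg}

Let $G$ be a connected complex reductive group whose inner product is rational on cocharacters. We identify a rational cocharacter with its generator in $\fg$. Let $X$ be a smooth $G$-variety, projective over an affine variety. Equip it with a linearised ample line bundle and a $K$-invariant Hermitian metric of positive curvature. Then $X$ is of class (K), with
\[
\ip{\mu(z)}{\xi}=\frac{d}{ds}\Big|_{s=0}\log\|e^{s\xi}\hat z\|,
\]
where $\hat z\neq0$ lies over $z$ in the dual bundle. Multiplying $\mu$ by a positive constant only rescales time, and does not affect $\beta_j$ for $j\geq1$.

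\subsection{The iterated balanced filtration}

The filtration is defined in \cite{IN} for algebraic stacks. One blows up the locus of maximal stabilisers, takes the optimal destabilising cocharacter of the lifted point, and continues with the limit of that point in the centre of its stratum. We use the form that this recursion takes in a Luna slice, and nothing else from \cite{IN}.

Let $x$ be semistable. Its orbit closure in $X^{ss}$ contains a unique closed orbit $Gy$. Let $N$ be the normal space to that orbit at $y$. By Luna's slice theorem \cite{Luna}, there is a $G_y$-invariant smooth subvariety through $y$, tangent to any prescribed invariant complement of $\fg\cdot y$, with an equivariant \'etale map to $N$. It identifies the fibre of $X^{ss}\to X^{ss}/\!\!/G$ through $x$ with $G\times_{G_y}\{\text{null vectors of }N\}$. After moving $x$ in its orbit, we may thus assume that it corresponds to a null vector $v$. Let $H$ be the identity component of $G_y$.
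\begin{enumerate}
\item If $v=0$, stop.
\item Otherwise, let $\lambda_1$ be a rational cocharacter of $H$ of least norm among those for which $v$ has only weights $\geq1$. It is unique up to conjugation by its parabolic subgroup \cite{Kempf}.
\item Let $N_1$ be the weight-one space of $\lambda_1$, and $v_1$ the component of $v$ in it. The point $[v_1]\in\PP(N_1)$ is semistable for the centraliser $L$ of $\lambda_1$ in $H$, when the linearisation is twisted by the rational character $\ip{\lambda_1}{\cdot}/|\lambda_1|^2$ so that $\lambda_1$ acts trivially \cite{Kirwan,Ness}. Repeat the construction with $(L,\PP(N_1),[v_1])$.
\end{enumerate}
The outcome is a sequence $(\lambda_1,\ldots,\lambda_r)$ of commuting rational cocharacters. It is taken up to conjugation by the parabolic subgroup $P$ of those $p\in G$ for which $a(t)pa(t)^{-1}$ is bounded, where $a=\exp\{-\frac12\sum_j\ell_j\lambda_j\}$. Translating the point conjugates the sequence. This is the \emph{iterated balanced filtration}.

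\subsection{Characterisation of the index matrices}

\begin{theorem}[Characterisation theorem]\label{T:alg}
Let $x\in X$ be semistable, and let $g$ be a flow line for $x$ with relatively compact trajectory; the last condition is automatic if $X$ is projective. Then \eqref{E:aim} holds with $\beta_0=0$ and $\beta_j=\lambda_j/2$, where $(\lambda_1,\ldots,\lambda_r)$ is the iterated balanced filtration of $g_0x$.

In particular, the iterated balanced filtration of $x$ has a representative $(\lambda_1',\ldots,\lambda_r')$ in $\fp$ such that
\begin{equation}\label{E:conj}
\log\bigl(g(t)^*g(t)\bigr)+\lambda_1'\log t+\lambda_2'\log\log t+\cdots+\lambda_r'\ell_r(t)=O(1).
\end{equation}
\end{theorem}

Relation \eqref{E:conj} is the conjecture of \cite{IN}.

\begin{proof}
Let $y$ be the limit of the trajectory. Choose an invariant section of the $m$th power of the bundle that does not vanish at $x$. It is a function $f$ on the dual bundle, constant along $g(t)\hat x$, and $|f(\hat z)|/\|\hat z\|^m$ is continuous on $X$. Hence $\|g(t)\hat x\|$ is bounded away from zero. Its logarithm has derivative $-|\mu(g(t)x)|^2$, so $\mu(y)=0$ and the section does not vanish at $y$. By the Kempf--Ness theorem \cite{KN}, $Gy$ is closed in $X^{ss}$.

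In Section~\ref{S:repr}, we may take $\sigma$ on $N$ to be the local inverse of Luna's map. It extends to $T$ by $\sigma(\eta\cdot y+v)=e^\eta\sigma(v)$ for $\eta\perp\fh$. As $\beta=0$, we have $N=N^0$. For large $\tau$, the point $\gamma(\tau)x$ corresponds to the null vector $v=v(\tau)$. If $v=0$, then both the recursion above and that of Addendum~\ref{A:rec} stop.

Otherwise, apply Section~\ref{S:repr} to $H$ and the point $[v]$ of the complex projective space $\PP(N)$, and mark the resulting objects with primes. Represent $y'$ by a unit vector, and put $\lambda_1=\beta'/(2|\beta'|^2)$. By Addendum~\ref{A:rec}, $\beta_1=\lambda_1/2$. The vector $y'$ is an eigenvector of $\beta'$, and $|\beta'|^2=\frac12\ip{\beta'y'}{y'}$; so $\lambda_1y'=y'$. By Proposition~\ref{P:eigen}(a), there is $\gamma'\in H$ with
\[
[\gamma'v]=[y'+v'^{\,0}+v'^{\,+}].
\]
So $\gamma'v$ has only weights $\geq1$ for $\lambda_1$, and its weight-one component is proportional to $y'+v'^{\,0}$.

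We check that $\lambda_1$ has least norm. Let $\xi$ be another real cocharacter of $H$ for which $\gamma'v$ has only weights $\geq1$. Conjugating by its parabolic subgroup $P_\xi$, we may assume that $\xi\in\fp$. Since $H=(H\cap K)P_\xi$, every point of $H[v]$ is a translate by $H\cap K$ of some $[u]$, where $u$ is a unit vector with only weights $\geq1$ for $\xi$. Then $|\nu(u)||\xi|\geq\ip{\nu(u)}{\xi}\geq\frac12$. Passing to the limit $y'$ gives $|\xi|\geq1/(2|\beta'|)=|\lambda_1|$. In particular, within a maximal torus, $\lambda_1$ is the point of least norm of a rational polyhedron. It is therefore rational, and it is the cocharacter of step~2 for $\gamma'v$.

On $\PP(N_1)$, the twisted linearisation of step~3 has moment map $[u]\mapsto\nu(u)/|u|^2-\beta'$, up to a constant factor. This vanishes at $y'$, so the $L$-orbit of $y'$ is closed in the semistable locus. Its normal space is $N'^{\,0}$, the identity component of its stabiliser is $H'$, and the linear chart $\sigma'$ restricts to a Luna slice. By Proposition~\ref{P:eigen}(b), $v'^{\,0}$ is the null vector that corresponds to $[y'+v'^{\,0}]$. The two recursions thus continue from the same data. All later changes of frame lie in $H'$, and so centralise $\lambda_1$.

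By induction, $x$ is described by $(0,\lambda_1/2,\ldots,\lambda_r/2;g_0)$ with $g_0=\cdots\gamma''\gamma'\gamma(\tau)$, and $(\lambda_j)$ is the iterated balanced filtration of $g_0x$. By Theorem~\ref{T:repr} and Proposition~\ref{P:rays}(a), relation \eqref{E:aim} holds after $g_0$ has been multiplied on the left by an element that centralises all $\lambda_j$. This does not change the filtration.

Finally, write $g_0=pk$ with $p\in P$ and $k\in K$, and put $\lambda_j'=k^{-1}\lambda_jk$. Then $Kg(t)$ is at bounded distance from $K\exp\{-\frac12\sum_j\ell_j(t)\lambda_j'\}$. In non-positive curvature, $|\xi_1-\xi_2|\leq d(Ke^{\xi_1},Ke^{\xi_2})$ for $\xi_1,\xi_2\in\fp$. This gives \eqref{E:conj}.
\end{proof}

\section{Special cases. II. Holomorphic vector bundles}\label{S:bundles}

Let $E$ be a holomorphic vector bundle of rank $\rho$ over a compact connected K\"ahler manifold $Z$. Assume that $E$ has a filtration by subbundles whose quotients are stable and have the same slope as $E$. On a Riemann surface, this just means that $E$ is semistable. Let $E_0$ be the direct sum of the quotients, with Dolbeault operator $\db_0$. Give it a metric $h_0$ that is a direct sum of Hermite--Einstein metrics \cite{UY}. The algebra $\fh$ of holomorphic endomorphisms of $E_0$ consists of the parallel ones. Its group of units $H$ is a product of general linear groups, and we give $\fh$ the $L^2$ inner product.

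Donaldson's heat flow \cite{Don} for a metric $h(t)$ on $E$ is
\begin{equation}\label{E:heat}
h^{-1}\dot h=-2(i\Lambda F_h-c),
\end{equation}
where $c$ is the Einstein constant. Its solutions exist for all $t\geq0$. For an isomorphism $g:E\to E_0$ of smooth bundles, $g^*g$ denotes the metric $h_0(g\,\cdot,g\,\cdot)$.

\begin{theorem}[Representation theorem for the heat flow]\label{T:bundle}
Let $h$ solve \eqref{E:heat}. There are a smooth isomorphism $g_0:E\to E_0$ and commuting Hermitian $\beta_1,\ldots,\beta_r\in\fh$ such that, with $a=\exp\{-\sum_{j\geq1}\ell_j\beta_j\}$, the eigenvalues of $h(t)$ with respect to $(a(t)g_0)^*(a(t)g_0)$ tend to $1$, uniformly on $Z$.
\end{theorem}

\begin{proof}
\emph{A finite-dimensional problem.} A smooth splitting identifies $E$ with $(E_0,\db_0+b)$, where $b$ is strictly upper triangular. Grade $\End E_0$ by the distance from the diagonal. Conjugation by $1+f$, with $f$ of degree $j\geq1$, changes $b$ by $-\db_0f$ in degree $j$, and otherwise only in higher degrees. By Hodge theory we can therefore arrange, degree by degree, that $\db_0^*b=0$.

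The conjugates of $b$ under $H$ span a finite-dimensional space $W$ of smooth forms annihilated by $\db_0^*$. With twice the $L^2$ inner product, $W$ is of class (V) for $H$. The vector $b$ is null, being strictly triangular.

By the K\"ahler identities, the endomorphism $i\Lambda F-c$ of $(\db_0+w,h_0)$ is
\[
\mathcal K(w)=-\db_0^*w-(\db_0^*w)^*+Q(w),\qquad Q(w)=-i\Lambda(w\wedge w^*+w^*\wedge w).
\]
For Hermitian $\xi\in\fh$ we have $\int_Z\tr(Q(w)\xi)=\ip{[\xi,w]}{w}_{L^2}$. So for $w\in W$, the orthogonal projection of $Q(w)$ onto $\fh$ is $\nu(w)$.

\emph{Approximate solutions.} Let $k$ be a flow line for $b$ in $W$, and put $w=kbk^{-1}$. Let $\phi$ be the Hermitian endomorphism, orthogonal to $\fh$, that solves $\nabla^*\nabla\phi=\nu(w)-Q(w)$. It depends quadratically on $w\in W$. Put $\tilde g=e^\phi k$ and $\tilde h=\tilde g^*\tilde g$. Conjugation by $\tilde g$ turns $\db_0+b$ into $\db_0+\tilde w$, where $\tilde w=w-\db_0\phi+O(|w|^3)$ in $C^1$. Hence, uniformly on $Z$,
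\[
\mathcal K(\tilde w)=Q(w)+\nabla^*\nabla\phi+O(|w|^3)=\nu(w)+O(|w|^3),\qquad
\dot{\tilde g}\tilde g^{-1}=-\nu(w)+O(|w|^4).
\]
So the defect $e(t)=\sup_Z|\frac12\tilde h^{-1}\dot{\tilde h}+i\Lambda F_{\tilde h}-c|_{\tilde h}$ is $O(|w|^3)$. By Proposition~\ref{P:null}(b), its integral is at most a constant times the initial value of $|w|$, as long as that value is bounded. (If $b=0$, the defect vanishes.)

\emph{Comparison.} Let $\Delta=2i\Lambda\db\partial$ be the non-negative Laplacian on functions. For time-dependent metrics $h_1,h_2$ with defects $e_1,e_2$, put $f=h_1^{-1}h_2$. The identity $F_{h_2}-F_{h_1}=\db_E(f^{-1}\partial_{h_1}f)$ gives, as in \cite{Don} and \cite[Lemma~3.1]{Simpson},
\begin{equation}\label{E:comp}
(\partial_t+\Delta)\tr f\leq2(e_1+e_2)\tr f-2\,|(\db_Ef)f^{-1/2}|_{h_1}^2 .
\end{equation}
Apply this to $\tilde h$ and $h$, in both orders. By the maximum principle, $f=\tilde h^{-1}h$ and its inverse are bounded. Integrating \eqref{E:comp} over space and time then shows that $\int_0^\infty\|\db_Ef\|^2_{L^2(\tilde h)}\,dt<\infty$.

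Put $f_1=\tilde gf\tilde g^{-1}$, so that $h=\tilde g^*f_1\tilde g$. Since $\tilde w\to0$ uniformly, there are $t_n\to\infty$ with $\|\db_0f_1(t_n)\|_{L^2}\to0$. The operator $\db_0$ on sections of $\End E_0$ has closed range and kernel $\fh$. So along a subsequence, $f_1(t_n)\to p^2$ in $L^2$, for some positive Hermitian $p\in H$.

\emph{Restarting.} Let $k_n$ be the flow line for $b$ on $[t_n,\infty)$ with $k_n(t_n)=pk(t_n)$. Let $\tilde h_n$ be the corresponding approximate solution, with defect $e_n$. Then $\int_{t_n}^\infty e_n\to0$. The function
\[
u_n=\tr(\tilde h_n^{-1}h)+\tr(h^{-1}\tilde h_n)\geq2\rho
\]
satisfies $u_n(t_n)\to2\rho$ in $L^1(Z)$. By \eqref{E:comp} and the maximum principle,
\[
u_n(t)\leq\exp\Bigl(2\int_{t_n}^\infty e_n\Bigr)\,e^{-(t-t_n)\Delta}u_n(t_n).
\]
The heat kernel is bounded for times $\geq1$. Hence $\sup_{t\geq t_n+1}\sup_Zu_n\to2\rho$. Thus the eigenvalues of $h$ with respect to $k_n^*k_n$ tend to $1$ as $n\to\infty$, uniformly on $Z\times[t_n+1,\infty)$.

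It follows that the curves $k_n$ form a Cauchy sequence for $d_\infty$ in the symmetric space of $H$. By Theorem~\ref{T:repr}, each is at distance zero from a logarithmic ray, with $\beta_0=0$. Proposition~\ref{P:rays}(b) supplies the required ray.
\end{proof}

\begin{remark}
The index matrices are those of the null vector $b\in W$, which is a representation of a quiver whose vertices are the distinct stable summands of $E_0$. They can therefore be computed by Addendum~\ref{A:rec}, or by the method of \cite{HKKP1}. On a Riemann surface, Theorem~\ref{T:bundle} sharpens the bounded remainder of \cite{HKKP2} to $o(1)$.
\end{remark}

\section{Examples}\label{S:examples}

\begin{example}[logarithms of every order]\label{Ex:torus}
Let $G$ be the group of matrices $\diag(e^{a_1},\ldots,e^{a_r})$, with the standard inner product. Let it multiply the $i$th coordinate of $\RR^r$ by $e^{a_1+\cdots+a_i}$, and take $x=(1,\ldots,1)$. In terms of $y_j=e^{-2a_j}$, equation \eqref{E:flow} reads
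\[
\dot y_j=\frac1{y_1\cdots y_{j-1}}\Bigl(1+\frac1{y_{j+1}}+\cdots+\frac1{y_{j+1}\cdots y_r}\Bigr).
\]
Each $y_j$ increases, so the bracket is bounded. By induction on $j$, the function $y_j$ is comparable to $\ell_{j-1}$. The bracket then tends to $1$, and a second induction gives $y_j\sim\ell_{j-1}$. Hence $a_j=-\frac12\ell_j+o(1)$ for $j=1,\ldots,r$.
\end{example}

\begin{example}[binary forms]
Let $SL_2(\CC)$ act on the projective space of forms of degree $2m\geq4$ in $u$ and $v$. A semistable form whose orbit is not closed in the semistable locus can be moved to
\[
u^mv^m+\sum_{j=i}^mc_ju^{m+j}v^{m-j},\qquad i\geq2,\quad c_i\neq0 .
\]
The closed orbit is that of $u^mv^m$. The group $H$ is the diagonal torus, and the sum is a null vector in the slice with least weight $2i$. So $r=1$ and $\lambda_1=\diag(1,-1)/(2i)$. By Theorem~\ref{T:alg}, $\|g(t)\|\sim Ct^{1/(4i)}$ for some $C>0$, whatever invariant K\"ahler metric in the given class is used.
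\end{example}

\begin{example}[Ricci flow on nilpotent groups]
Let the identity component of $GL_n(\RR)$ act on the space of skew bilinear maps $\RR^n\times\RR^n\to\RR^n$, and let $x$ be a nilpotent Lie bracket. For a suitably scaled inner product, $\nu(x)$ is the Ricci operator of the corresponding left-invariant metric, and $g^*g$ solves the Ricci flow when $g$ solves \eqref{E:flow}; see Lauret \cite{Lauret}. The vector $x$ is null, so $\beta_0=0$. By Theorem~\ref{T:repr}, every left-invariant Ricci flow on a nilpotent Lie group therefore has the form
\[
(1+o(1))\sum_{i=1}^n t^{b_{i1}}(\log t)^{b_{i2}}\cdots\ell_{r-1}(t)^{b_{ir}}\;\theta_i\otimes\theta_i
\]
in a fixed left-invariant coframe $\theta_1,\ldots,\theta_n$. The exponents depend only on the Lie algebra.
\end{example}

\end{document}
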